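# Exponential growth of free and based loop space homology in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply connected space of finite type and every field, the homology of the free loop space has the same exponential growth rate as that of the based loop space. For a simply connected finite complex, both grow either polynomially or exponentially. This proves the conjecture of Vigué-Poirrier on free loop spaces of rationally hyperbolic spaces, and the conjecture of Félix, Halperin and Thomas on mod $p$ loop space homology. We give applications to closed geodesics, topological cyclic homology and spaces of $h$-cobordisms.

## 1. Introduction

Hess [Hs] constructed algebraic models for the free loop space $LX$ and, for special $X$, for its homotopy orbits and for the topological cyclic homology $TC(X;2)$. She computed the cohomology of the last for odd spheres. These objects matter because they carry information about closed geodesics and about diffeomorphisms. Here we determine how large their homology is, for all simply connected finite complexes and all primes.

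Throughout, $X$ is a simply connected CW complex of finite type and $k$ is $\mathbb Q$ or $\mathbb F_p$. Other fields give the same Betti numbers. For a space or spectrum $Z$ put
$$b_i(Z)=\dim H_i(Z;k),\qquad \beta_Z(n)=\sum_{i\le n}b_i(Z),\qquad P_Z(t)=\sum_i b_i(Z)t^i.$$
Put also
$$r_j=\dim_k\pi_j(X)\otimes k,\qquad R(n)=1+\sum_{j\le n}r_j.$$
The *rate* of a function $f\ge1$ is $\limsup_n \frac1n\log f(n)\in[0,\infty]$.

### Previous results

**Based loops.** Félix, Halperin and Thomas proved the rational dichotomy [FHT1], [FHT4, §33]. If $k=\mathbb Q$ and $X$ has finite Lusternik–Schnirelmann category, then either $R$ is bounded or $R$ has positive rate. In the second case $X$ is called *rationally hyperbolic*.

For $k=\mathbb F_p$ and $X$ finite, they proved that $\beta_{\Omega X}(n)$ is either bounded by a polynomial or at least $K^{\sqrt n}$ for some $K>1$. They conjectured that the growth in the second case is exponential [FHT2, FHT3]. This was known for primes that are large compared with $\dim X$. That $R$ and $\beta_{\Omega X}$ have the same rate mod $p$ is due to Henn [He], Iriye [Ir] and Burklund–Senger [Bu].

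**Free loops.** Following Gromov [Gr], Vigué-Poirrier [V] conjectured that $H_*(LX;\mathbb Q)$ grows exponentially whenever $X$ is rationally hyperbolic. This was known for wedges of spheres [V], for coformal spaces and connected sums [La], and for further families built from special fibrations and cell attachments [FHT5, HT].

The weaker statement that the $b_i(LX)$ are unbounded when $X$ is finite and $H^*(X;k)$ needs two generators is due to Vigué-Poirrier and Sullivan [VS] over $\mathbb Q$. Jones and McCleary [JM] proved it mod $p$ for closed manifolds whose loop homology grows polynomially. A recent preprint of Ndombol [Nd] announces unboundedness in general. We do not use that preprint.

### New results

**Theorem A.** *For every $X$ and $k$, the functions $\beta_{LX}$, $\beta_{\Omega X}$ and $R$ have the same rate.*

The assertion about $LX$ is the new one. Call the common rate $\alpha=\alpha_k(X)$.

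**Theorem B.** *Suppose that $\operatorname{cat}X<\infty$.*

1. *If $\alpha=0$, then $R(n)\le\exp(O(\log^4n))$.*
2. *If $\alpha>0$, there is $C>1$ such that $\beta_{LX}(n)$, $\beta_{\Omega X}(n)$ and $R(n)$ are at least $C^n$ for all large $n$.*

A rationally hyperbolic space has $\alpha_{\mathbb Q}>0$, so Theorem B proves **Vigué-Poirrier's conjecture**.

**Theorem C.** *If $X$ is a finite complex and $\alpha_k(X)=0$, then $\beta_{\Omega X}$ and $\beta_{LX}$ are bounded by polynomials.*

Theorems B and C prove **the Félix–Halperin–Thomas conjecture at every prime**, together with its analogue for free loop spaces. Call a finite complex *$k$-hyperbolic* if $\beta_{\Omega X}$ is not bounded by a polynomial. A rationally hyperbolic finite complex is $k$-hyperbolic for every $k$.

**Corollary D.** *Let $M$ be a closed simply connected manifold.*

1. *If $M$ is $k$-hyperbolic for some $k$, then for every bumpy metric, hence for a generic metric, the number of geometrically distinct closed geodesics of length at most $T$ grows at least exponentially in $T$.*
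2. *If the ring $H^*(M;\mathbb Z)$ is not generated by one element, then every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics.*

**Corollary E.** *Let $X$ be a simply connected finite complex.*

1. *The mod $p$ homology of $TC(X;p)$ grows exponentially, with rate $\alpha_{\mathbb F_p}(X)$, if $X$ is $\mathbb F_p$-hyperbolic. Otherwise it grows at most polynomially.*
2. *If $X$ is a $k$-hyperbolic compact smooth manifold, with stable $h$-cobordism space $\mathcal H(X)$, then $\sum_{1\le j\le n}\dim\pi_j\mathcal H(X)\otimes k$ grows at least exponentially.*

Rates are upper limits. We do not prove that $\frac1n\log\beta_{LX}(n)$ converges.

### Method

For Theorem A we compare $LX$ with the free loop space of the $n$-connected cover of $X$. A comparison of this kind for one fixed fibration appears in [FHT5]. We make it uniform in $n$. Passing to the cover costs a factor controlled by the homotopy in degrees at most $n$. It gains a factor controlled by the homotopy in degrees between $n$ and $2n$. Under exponential growth the gain is larger.

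Theorem B adapts the nilpotence argument of [FHT1] to characteristic $p$. The Steenrod algebra introduces a quasi-polynomial error, which leaves open a range of intermediate growth. Section 6 excludes that range by an argument about Hopf algebras of finite depth.

## 2. Counting in Hopf algebras

For a graded vector space $V$ we write $V(t)$ for its Hilbert series. We write $\preceq$ for coefficientwise inequality of series.

If numbers $w_i\in(0,1]$ have sum $\mu\ge2b$, where $b\ge1$ is an integer, then
$$\sum_{i_1<\dots<i_b}w_{i_1}\cdots w_{i_b}\ \ge\ \frac{\mu(\mu-1)\cdots(\mu-b+1)}{b!}\ \ge\ \Big(\frac{\mu}{2b}\Big)^b. \tag{2.1}$$
The first inequality follows by choosing the factors one at a time.

Let $B$ be a connected, graded-commutative Hopf algebra of finite type over $k$. Let $J$ be its augmentation ideal and $H=B^\vee$ its graded dual. The Hopf algebra $\operatorname{gr}B=\bigoplus_aJ^a/J^{a+1}$, graded by the original degree, is commutative and generated by primitives. In particular it is cocommutative. Put $\bar H=(\operatorname{gr}B)^\vee$.

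The dual of a commutative, primitively generated Hopf algebra is commutative, and in characteristic $p$ its elements of positive degree have zero $p$th power. By Borel's theorem [MM, §§4, 7], such a dual is a tensor product of algebras of the following kinds:

- $\Lambda(x)$, with $|x|$ odd and $\operatorname{char}k\ne2$;
- $k[x]/(x^p)$, with $k=\mathbb F_p$ and either $|x|$ even or $p=2$;
- $k[x]$, with $k=\mathbb Q$ and $|x|$ even.

Let $g_d$ be the number of factors of $\bar H$ with $|x|=d$. It is also the dimension of the space of primitives of $\operatorname{gr}B$ in degree $d$. If $\varphi_d=1+t^d+\cdots$ is the Hilbert series of such a factor, then
$$B(t)=\prod_d\varphi_d(t)^{g_d}.$$
So $g_1,\dots,g_T$ are determined by the coefficients of $B(t)$ through degree $T$. Put $\gamma_B^{\le T}(t)=\sum_{d\le T}g_dt^d$. Since $\log(1+x)\ge x/2$ on $[0,1]$,
$$\gamma_B^{\le T}(t)\le2\log B(t)\qquad(0<t<1). \tag{2.2}$$
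Also $\dim(J/J^2)^d\le g_d$.

Write $\operatorname{Ext}^{s,u}_H$ for $\operatorname{Ext}_H^s(k,k)$ in internal degree $u$. The three kinds of factor have familiar Ext algebras. Each is polynomial or exterior on one class of bidegree $(1,d)$, except that $k[x]/(x^p)$ with $p$ odd has an additional polynomial generator of bidegree $(2,pd)$.

There are two consequences. First, the square-free products of linearly independent homogeneous elements of $\operatorname{Ext}^1_{\bar H}$ are linearly independent. Second, counting monomials with at most $m$ factors gives
$$\sum_{s\le m}\ \sum_{u\le T}\dim\operatorname{Ext}^{s,u}_{\bar H}\;t^u\ \le\ \big(1+2\gamma_B^{\le T}(t)\big)^m\qquad(0<t\le1). \tag{2.3}$$

**Lemma 2.1.**

(a) *The square-free products of linearly independent homogeneous primitives of $B$ are linearly independent.*

(b) *$\dim\operatorname{Ext}_H^{s,u}\le\dim\operatorname{Ext}_{\bar H}^{s,u}$.*

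(c) *Let $x_1,\dots,x_r$ be homogeneous primitives of $B$ that are linearly independent modulo $J^2$. Let $U$ be the span of the cobar cocycles $[x_{i_0}|\cdots|x_{i_m}]$ with $i_0<\dots<i_m$. In internal degree $u$, the kernel of $U\to\operatorname{Ext}_H^{m+1}$ has dimension at most $\dim\operatorname{Ext}_{\bar H}^{m,u}$.*

(d) *Let $C\subset B$ be a graded subspace containing $1$, with $\Delta C\subset B\otimes C$ and $C^d=0$ for $0<d\le n$. Then $\dim C^d\le g_d$ for $n<d\le2n$.*

*Proof.* (a) The iterated reduced coproduct $J\to J^{\otimes b}$ kills products of fewer than $b$ primitives. It sends a square-free product of $b$ of them to the signed sum of the tensors obtained by permuting the factors. These sums are linearly independent. Apply this to the longest products in a linear relation.

(b) Filter the cobar complex $\mathcal C^s=J^{\otimes s}$ by total $J$-adic weight. The differential preserves the filtration, which is finite in each internal degree. The associated graded complex is the cobar complex of $\operatorname{gr}B$. Passing to the associated graded complex cannot decrease the dimension of cohomology.

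(c) Regard $U$ as a subcomplex of $\mathcal C$ concentrated in cohomological degree $m+1$. By the long exact sequence, the kernel in question is a quotient of $H^m(\mathcal C/U)$. In each internal degree,
$$\dim H^m(\mathcal C/U)\le\dim H^m(\operatorname{gr}\mathcal C/\operatorname{gr}U).$$
By hypothesis, $\operatorname{gr}U$ is spanned by the same tensors in the classes of the $x_i$ in $J/J^2\subset\operatorname{Ext}^1_{\bar H}$. It therefore injects into $\operatorname{Ext}^{m+1}_{\bar H}$. Hence $H^m(\operatorname{gr}\mathcal C/\operatorname{gr}U)=\operatorname{Ext}^m_{\bar H}$.

(d) Give $C$ the induced filtration. Then $\Delta(\operatorname{gr}C)\subset\operatorname{gr}B\otimes\operatorname{gr}C$. Since $\operatorname{gr}B$ is cocommutative, $\Delta(\operatorname{gr}C)\subset\operatorname{gr}C\otimes\operatorname{gr}C$. For degree reasons, the elements of $\operatorname{gr}C$ in degrees $n<d\le2n$ are primitive. ∎

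## 3. Connected covers

For $k=\mathbb F_p$, put $a_i=1+\dim\mathcal A^i+\dim(\pi_i^s\otimes\mathbb F_p)$. Here $\mathcal A$ is the Steenrod algebra and $\pi_i^s$ is the $i$th stable stem. For $k=\mathbb Q$, put $a_i=1$. Then
$$\log a_i=O(\log^3(i+2)).$$
For $\mathcal A^i$ this follows from the Milnor basis. For the stable stems it is the bound obtained from the May spectral sequence in [Bu, Theorem 1.3].

For $0<t<1$ define
$$A(t)=\sum_ia_it^i,\qquad \kappa=\kappa(t)=\frac{A(t)}{t^2(1-t)},\qquad S(n)=S(n;t)=1+\sum_{j\le n}r_jt^j.$$
We also write $S(n;1)=R(n)$. The number $\kappa$ is finite and at least $\max(A(t),1/t)$. It does not depend on $n$. Splitting the sum $A(1-1/n)$ at $i=n^2$ gives
$$\log\kappa(1-1/n)=O(\log^3n). \tag{3.1}$$

Write $\pi_j=\pi_j(X)$. This group is a sum of cyclic groups of infinite or prime power order, exactly $r_j$ of which remain nonzero after tensoring with $k$. The others have $k$-acyclic Eilenberg–Mac Lane spaces. By the computations of Serre and Cartan, for a cyclic group $G$ and $e\ge1$, the algebra $H^*(K(G,e);k)$ has at most $a_i$ generators in degree $e+i$ and none below degree $e$. Since $-\log(1-t^d)\le t^d/(1-t)$, we obtain
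$$\log P_{K(\pi_j,e)}(t)\le\kappa\,r_jt^j\qquad\text{if }e\ge\max(1,j-2). \tag{3.2}$$

For a fibration with trivial monodromy, the Serre spectral sequence gives $P_{\rm total}\preceq P_{\rm base}P_{\rm fibre}$. Apply this to the Postnikov towers of $X$ and $\Omega X$, and to the fibration $LX\to X$. This gives
$$\log P_{\Omega X}(t)\le\kappa S(\infty),\qquad\log P_{LX}(t)\le2\kappa S(\infty). \tag{3.3}$$

Let $X'$ be $X$, a connected cover of $X$, or a Postnikov section of $X$. Through degree $T$, the cohomology of $\Omega X'$ depends only on the $(T+1)$st Postnikov section of $X'$. Applying (2.2) and (3.3) to that section gives
$$\gamma^{\le T}_{H^*(\Omega X')}(t)\le2\kappa\,S(T+1). \tag{3.4}$$

Now let $n\ge2$. Let $F=X\langle n\rangle$ be the $n$-connected cover of $X$, and put
$$V_n=\bigoplus_{n<j\le2n}H^j(F;k).$$

**Lemma 3.1.** $S(2n)-S(n)\le\kappa\,V_n(t)$.

*Proof.* By Freudenthal's theorem, $\pi_j=\pi_j(\Sigma^\infty F)$ for $n<j\le2n$. After localization at $p$, or rationalization, $\Sigma^\infty F$ has a cell structure with $b_i(F)$ cells in each dimension $i>n$ and no others. The cellular filtration gives $r_j\le\sum_{n<i\le j}b_i(F)a_{j-i}$. Multiply by $t^j$ and sum. ∎

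From now on, $Z$ denotes either $\Omega X$ or $LX$, and $\widetilde Z$ is its universal cover.

**Lemma 3.2.** *There is a constant $c$ with $b_i(\widetilde Z)\le c(i+1)^c\,b_i(Z)$ for all $i$.*

*Proof.* We treat $Z=LX$. For $\Omega X$, replace the base $X$ below by a point.

We have $\pi_1(LX)=\pi_1(\Omega X)=\pi_2$. So $\widetilde Z\to Z$ is a finite composite of connected coverings $Z''\to Z'$ whose deck groups $\langle\tau\rangle$ are infinite cyclic or of prime order. It suffices to treat one of them.

If the order of $\tau$ is $p=\operatorname{char}k$, the local system $k[\langle\tau\rangle]$ is an iterated extension of $p$ trivial systems. Hence $b_i(Z'')\le p\,b_i(Z')$.

In the other cases, the Wang sequence or the transfer shows that the cokernel of $\tau-1$ on $H_i(Z'')$ has dimension at most $b_i(Z')$. The space $Z''$ fibres over $X$, and its fibre is a connected cover of $\Omega X$. The map $\tau$ preserves the fibres. It acts trivially on their homology, because a deck transformation of a connected cover of an $H$-space is homotopic to the identity. The Serre spectral sequence gives $(\tau-1)^{i+1}=0$ on $H_i(Z'')$. Thus $b_i(Z'')\le(i+1)b_i(Z')$. ∎

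**Proposition 3.3.** *Let $v$ run over a homogeneous basis of $V_n$. Then*
$$\prod_v\big(1+t^{|v|-1}\big)\ \preceq\ P_{\widetilde Z}(t)\,\Theta_n(t),$$
*where $\Theta_n$ is a series with nonnegative coefficients and $\log\Theta_n(t)\le2\kappa S(n)$ for $0<t<1$.*

*Proof.* The cohomology suspension $\sigma:H^j(F)\to H^{j-1}(\Omega F)$ is injective for $n<j\le2n$, and its values are primitive. It factors through $H^{j-1}(LF)$, by pulling back along the evaluation map $S^1\times LF\to F$ and taking the slant product with $[S^1]$.

So the square-free products of the classes $\sigma v$ lie in the image of the algebra map $H^*(LF)\to H^*(\Omega F)$. They are linearly independent by Lemma 2.1(a). Thus the left side is bounded coefficientwise by both $P_{\Omega F}$ and $P_{LF}$.

Apply $L$ to the Whitehead tower of $X$. The map $L(X\langle2\rangle)\to\widetilde{LX}$ has homotopy fibre $K(\pi_2,1)$. For $j\ge3$, the map $L(X\langle j\rangle)\to L(X\langle j-1\rangle)$ has homotopy fibre
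$$LK(\pi_j,j-1)\simeq K(\pi_j,j-1)\times K(\pi_j,j-2).$$
All these base spaces are simply connected. Hence $P_{LF}\preceq P_{\widetilde{LX}}\,\Theta_n$, where
$$\Theta_n=P_{K(\pi_2,1)}\prod_{j=3}^nP_{K(\pi_j,j-1)}P_{K(\pi_j,j-2)}.$$
For based loops, $\Omega(X\langle2\rangle)\simeq\widetilde{\Omega X}$ and the successive fibres are $K(\pi_j,j-2)$. So the same $\Theta_n$ works. The bound on $\Theta_n(t)$ follows from (3.2). ∎

## 4. Proof of Theorem A

Let $\rho_\pi$ and $\rho_Z$ be the radii of convergence of $\sum r_jt^j$ and $P_Z$, each replaced by $1$ if it exceeds $1$. The rates of $R$ and $\beta_Z$ are $-\log\rho_\pi$ and $-\log\rho_Z$. By (3.3), $\rho_Z\ge\rho_\pi$.

Conversely, let $0<t<\rho_Z$. Then $P_{\widetilde Z}(t)<\infty$ by Lemma 3.2. Taking logarithms in Proposition 3.3 gives
$$\tfrac12V_n(t)\le\log P_{\widetilde Z}(t)+2\kappa S(n).$$
Since $S(n)\ge1$, Lemma 3.1 now gives
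$$S(2n)\le\big(1+4\kappa^2+2\kappa\log P_{\widetilde Z}(t)\big)\,S(n)\qquad\text{for all }n\ge2.$$
The constant does not depend on $n$. Therefore $S(n)$, and with it $r_nt^n$, is bounded by a polynomial in $n$. This forces $t\le\rho_\pi$. Hence $\rho_Z=\rho_\pi$. ∎

## 5. Finite category: proof of Theorem B

Fix an integer $m\ge1$ with $\operatorname{cat}X\le m$. Thus $X$ is covered by $m+1$ open sets, each contractible in $X$. Put
$$\lambda=\lambda(t)=80(m+1)^2\kappa^4.$$

### 5.1. A large increase forces a larger one

**Proposition 5.1.** *Let $n\ge2$ and $0<t<1$. If $S(2n)\ge\lambda S(n)$, then*
$$S\big(2(m+1)n\big)\ \ge\ \lambda^{-1}S(2n)^{1+1/m}.$$

*Proof.* Let $F=X\langle n\rangle$, and let $Y$ be the $n$th Postnikov section of $X$. There is a principal fibration
$$\Omega Y\xrightarrow{\ \partial\ }F\longrightarrow X.$$
Let $W$ be the kernel of $\partial^*$ on $V_n$.

*Step 1: $W$ is large.* The map $\partial$ is $\Omega Y$-equivariant. So $C=\partial^*H^*(F)$ satisfies $\Delta C\subset H^*(\Omega Y)\otimes C$. It vanishes in degrees $1,\dots,n$. By Lemma 2.1(d), (2.2), and (3.3) applied to $Y$,
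$$(\partial^*V_n)(t)\le2\log P_{\Omega Y}(t)\le2\kappa S(n).$$
Together with Lemma 3.1 and the hypothesis, this gives
$$W(t)\ \ge\ \frac{S(2n)}\kappa-3\kappa S(n)\ \ge\ \frac{S(2n)}{2\kappa}\ \ge\ 2(m+1). \tag{5.1}$$

*Step 2: every product of $m+1$ elements of $W$ vanishes in $H^*(F)$.* Pull back the open cover of $X$ to $F$. By homotopy lifting, the inclusion into $F$ of each of the $m+1$ resulting sets is homotopic to a map into the fibre $\Omega Y$. So elements of $W$ restrict to zero on each of these sets. The relative cup product proves the claim.

*Step 3: counting the relations.* Put $B=H^*(\Omega F)$ and $H=B^\vee$. Choose a homogeneous basis $w_1,\dots,w_r$ of $W$. The primitives $\sigma w_i$ are linearly independent and lie in degrees between $n$ and $2n-1$. The decomposables of $B$ begin in degree $2n$. So Lemma 2.1(c) applies to the $\sigma w_i$. Let $U$ be the space defined there. By (2.1) and (5.1),
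$$U(t)\ge\Big(\frac{S(2n)}{4(m+1)\kappa}\Big)^{m+1}. \tag{5.2}$$

We use the Rothenberg–Steenrod spectral sequence [RS]. It is a spectral sequence of algebras
$$E_2^{s,u}=\operatorname{Ext}_H^{s,u}\ \Longrightarrow\ H^{s+u}(F),\qquad d_a:E_a^{s,u}\to E_a^{s+a,u-a+1},$$
in which $w_i$ is represented by $[\sigma w_i]\in E_2^{1,*}$. The image of $U$ in $E_2^{m+1,*}$ therefore consists of permanent cycles. By Step 2 they vanish in $E_\infty$, so they are boundaries. Hence the dimension of this image in internal degree $u$ is at most
$$\sum_{s=0}^{m-1}\dim E_2^{s,u+m-s}.$$
Adding the dimension of the kernel of $U\to E_2$, and using Lemma 2.1(b) and (c), we get
$$\dim U^u\le\sum_{s=0}^m\dim\operatorname{Ext}_{\bar H}^{s,u+m-s}.$$

The space $U$ lies in internal degrees at most $(m+1)(2n-1)$. So all internal degrees needed on the right are at most $T=2(m+1)n-1$. By (2.3) and (3.4),
$$U(t)\le t^{-m}\big(1+4\kappa S(T+1)\big)^m\le\big(5\kappa^2S(T+1)\big)^m.$$
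Compare this with (5.2), take $m$th roots, and use $1+1/m\le2$. ∎

For $k=\mathbb Q$, Step 2 can be checked on the rationalization of $X$. So finite rational category suffices in that case.

### 5.2. Iteration

Write $S_i=S_i(t)=S(2^i;t)$. Fix an integer $\ell$ with $2^\ell\ge m+1$, and put $\eta=1+\frac1{2m}$. Call an index $i\ge2$ a *jump at $t$* if
$$S_i\ge\lambda S_{i-1}\qquad\text{and}\qquad S_i\ge\lambda^{2m(\ell+1)}.$$

**Lemma 5.2.** *Let $0<t<1$.*

(a) *If there is no jump at $t$, then $S_i\le(1+r_2)\lambda^{2m(\ell+1)+i}$ for all $i\ge1$.*

(b) *If there is a jump at $t$, then $S_i\to\infty$, and $S_{i+2\ell}\ge S_i^\eta$ for all large $i$.*

*Proof.* (a) For every $i\ge2$ we have $S_i\le\max(\lambda S_{i-1},\lambda^{2m(\ell+1)})$. Also $S_1\le1+r_2$. Use induction.

(b) Let $i$ be a jump. Proposition 5.1 gives
$$S_{i+\ell}\ge\lambda^{-1}S_i^{1+1/m}\ge\lambda^\ell S_i^\eta.$$
So some $j$ with $i<j\le i+\ell$ satisfies $S_j\ge\lambda S_{j-1}$. The last such $j$ satisfies $S_j\ge\lambda^{-\ell}S_{i+\ell}\ge S_i^\eta$. It is therefore again a jump.

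We obtain an infinite sequence of jumps with gaps at most $\ell$, along which $S$ is raised at least to the power $\eta$ at each step. For large $i$, the interval $[i,i+2\ell]$ contains two consecutive terms of this sequence. Since $S_i$ is nondecreasing, (b) follows. ∎

**Proof of Theorem B(1).** If $\alpha=0$, then $S(\infty;t)<\infty$ for all $t<1$. So there is no jump at any $t$. By Lemma 5.2(a) and (3.1),
$$S(2n;1-1/n)\le\exp(O(\log^4n)). \tag{5.3}$$
Since $(1-1/n)^n\ge1/4$ for $n\ge2$, the same bound holds for $R(n)$. ∎

### 5.3. Proof of Theorem B(2)

Suppose that $\alpha>0$. For $e^{-\alpha}<t<1$, the function $S(n;t)$ is not bounded by a polynomial in $n$. By Lemma 5.2(a), there is a jump at $t$.

Fix $t'$ and $t_*$ with $e^{-\alpha}<t'<t_*<1$. By Lemma 5.2(b), $S_{i+2\ell}(t')-S_i(t')\ge1$ for large $i$. This difference involves only degrees above $2^i$, so $S_{i+2\ell}(t_*)\ge(t_*/t')^{2^i}$. Thus there is $c>0$ such that
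$$R(2^i)\ge S_i(t_*)\ge e^{c2^i}\qquad\text{for all large }i. \tag{5.4}$$
This proves the assertion for $R$.

By (5.4), $R(2^i)\le t_*^{-2^i}S_i(t_*)$ is at most a fixed power of $S_i(t_*)$ for large $i$. Applying Lemma 5.2(b) a bounded number of times, we find an integer $h\ge1$ such that
$$S_{i+h}(t_*)\ge R(2^{i+1})^2\qquad\text{for all large }i. \tag{5.5}$$

Define $\theta>1$ by $\theta^{h+1}=1/t_*$. Put $t_a=\theta^{-a-1}$ for $0\le a\le h$, so that $t_h=t_*$. Let $\bar\kappa=\max_a\kappa(t_a)$, and fix $\varepsilon>0$ with
$$2\bar\kappa\varepsilon<2^{-h-2}\log\theta. \tag{5.6}$$

Let $N$ be large. We shall choose $n$ and $t$ so that Proposition 3.3 gives a lower bound for $\beta_Z(N)$.

Let $i$ be the largest integer with $R(2^i)\le\varepsilon N/2$. Then $i\to\infty$ as $N\to\infty$, and $2^i=O(\log N)$ by (5.4). We have $S_i(t_0)\le\varepsilon N$. By (5.5), $S_{i+h}(t_h)\ge(\varepsilon N/2)^2>\varepsilon N$. So there is an $a$ with $0\le a<h$ and
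$$S_{i+a}(t_a)\le\varepsilon N<S_{i+a+1}(t_{a+1}).$$
Put $t=t_a$ and $n=2^{i+a}$. Then $S(n;t)\le\varepsilon N$.

The terms of degree at most $2^i$ contribute at most $\varepsilon N/2$ to $S(2n;t_{a+1})$. Replacing $t_{a+1}$ by $t=\theta t_{a+1}$ multiplies each of the other terms by at least $\theta^{2^i}$. Hence $S(2n;t)\ge\theta^{2^i}\varepsilon N/2$. For large $N$, Lemma 3.1 then gives
$$V_n(t)\ge\theta^{2^{i-1}}N.$$

Put $b=\lfloor N/2n\rfloor$. Then $2b\le N$. Since $n=O(\log N)$, we also have $b\ge N/4n\ge N/2^{i+h+1}$. On the left side of Proposition 3.3, the terms that are products of $b$ of the monomials $t^{|v|-1}$ have degree at most $N$. By (2.1), their sum is at least
$$\big(V_n(t)/2b\big)^b\ \ge\ \theta^{2^{i-1}b}\ \ge\ \theta^{N/2^{h+2}}.$$
On the right side, the terms of degree at most $N$ have sum at most $\beta_{\widetilde Z}(N)\Theta_n(t)$. Therefore
$$\beta_{\widetilde Z}(N)\ \ge\ \theta^{N/2^{h+2}}e^{-2\bar\kappa\varepsilon N}.$$
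By (5.6) and Lemma 3.2, there is $C>1$ with $\beta_Z(N)\ge C^N$ for all large $N$. ∎

## 6. Finite depth: proof of Theorem C

Let $X$ be a finite complex with $\alpha=0$. Since $P_{LX}\preceq P_XP_{\Omega X}$, it suffices to treat $\Omega X$.

For $k=\mathbb Q$, the rational dichotomy shows that $\pi_*(X)\otimes\mathbb Q$ is finite-dimensional. So $H^*(\Omega X;\mathbb Q)$ is a finitely generated commutative algebra and has polynomial growth.

For the rest of this section $k=\mathbb F_p$. We need two known properties of $B=H^*(\Omega X)$ and $H=H_*(\Omega X)$.

**Finite depth** [FHLT, Theorem A]. *There is $s\le\operatorname{cat}X$ with $\operatorname{Ext}^s_H(k,H)\ne0$.*

**Bounded height.** *Let $q\ge\max(2,\dim X)$ be a power of $p$. Then $x^q=0$ for every $x\in B$ of positive degree.*

We recall the proof of the second property. The Eilenberg–Moore filtration $F_0\subset F_1\subset\cdots$ of $B$ is exhaustive and is preserved by Steenrod operations [Re]. The quotient $F_a/F_{a-1}$ is a subquotient of $(\Sigma^{-1}\widetilde H^*X)^{\otimes a}$, so it lies in degrees between $a$ and $a(\dim X-1)$. A class $x$ of degree $d$ therefore belongs to $F_d$. If $p$ and $d$ are odd, then $x^2=0$. Otherwise $x^q$ is obtained from $x$ by a Steenrod operation and so lies in $F_d$, which vanishes in degree $qd$.

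The main step is purely algebraic.

**Proposition 6.1.** *Let $B$ be a connected, graded-commutative Hopf algebra of finite type over $\mathbb F_p$, with augmentation ideal $J$ and dual $H$. Suppose that $x^q=0$ for all $x\in J$ and some fixed $q\ge2$. Suppose also that $\operatorname{Ext}^s_H(k,H)\ne0$ for some $s$. Put*
$$D_i=\sum_{2^i\le d<2^{i+1}}\dim(J/J^2)^d.$$
*If $D_i\le\exp(O(i^4))$, then the sequence $(D_i)$ is bounded.*

*Proof.* Let $B_n$ be the subalgebra of $B$ generated by the elements of degree less than $n$. It is a finite-dimensional sub Hopf algebra. In particular it is a submodule of the left $H$-module $B=H^\vee$. We grade modules homologically, so that $B$ lies in nonpositive degrees.

The antipode interchanges left and right modules, and $\operatorname{Ext}^s_H(k,H)$ is the graded dual of $\operatorname{Tor}_s^H(k,B)$. So the latter contains a nonzero class, of some internal degree $\delta$. Tor commutes with the union $B=\bigcup B_n$. Hence, for all large $n$,
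$$\operatorname{Tor}_s^H(k,B_n)\longrightarrow\operatorname{Tor}_s^H(k,B_{2n})\quad\text{is nonzero in degree }\delta. \tag{6.1}$$
Fix such an $n$, of the form $2^i$.

*Step 1: factor the inclusion $B_n\subset B_{2n}$ into $s+1$ inclusions.* Put
$$\Gamma=B_{2n}^\vee,\qquad I=(B/\!/B_{2n})^\vee\subset H,\qquad Q=(B_{2n}/\!/B_n)^\vee\subset\Gamma.$$
By [MM, §4], $H$ is free over $I$ and $\Gamma=H\otimes_Ik$. Likewise $\Gamma$ is free over $Q$ on either side, and the kernel of $\Gamma\to B_n^\vee$ is $\Gamma Q^+=Q^+\Gamma$.

The Hopf algebra $B_{2n}/\!/B_n$ vanishes in degrees $0<d<n$. It is generated by its part in degrees $n\le d<2n$. That part has dimension $D_i$, and it consists of primitives for degree reasons. By the structure theorem recalled in Section 2, $Q$ is a tensor product of at least $D_i$ algebras $\Lambda(x)$ or $k[x]/(x^p)$. Group the factors to obtain a decomposition of algebras
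$$Q=Q_0\otimes\cdots\otimes Q_s,\qquad\dim Q_e\ge2^{\lfloor D_i/(s+1)\rfloor}.$$
Let $\omega_e$ span the top degree of $Q_e$. It lies in every nonzero homogeneous ideal of $Q_e$. Define left ideals $N_0\subset N_1\subset\dots\subset N_{s+1}=\Gamma$ by
$$N_e=\Gamma\omega_e\cdots\omega_s\cong\Gamma\otimes_QQ\omega_e\cdots\omega_s.$$

Let $T$ be the top degree of $\Gamma$. A finite-dimensional connected Hopf algebra is a Frobenius algebra [Ma, Chapter 12]. So there is an isomorphism of left modules $B_{2n}=\Gamma^\vee\cong\Gamma$ that raises degrees by $T$.

The submodule $B_n$ consists exactly of the elements killed by the ideal $\Gamma Q^+$. The module $N_0$ is killed by this ideal, because $Q^+\Gamma=\Gamma Q^+$. Its dimension is $\dim\Gamma/\dim Q=\dim B_n$. Thus the isomorphism carries $B_n$ onto $N_0$. By (6.1), the composite
$$\operatorname{Tor}_s^H(k,N_0)\to\operatorname{Tor}_s^H(k,N_1)\to\dots\to\operatorname{Tor}_s^H(k,N_{s+1}) \tag{6.2}$$
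is nonzero in degree $T+\delta$.

*Step 2: find a free $Q_e$-module in the homology of $I$.* Consider the right $\Gamma$-modules
$$M_b=\operatorname{Tor}_b^H(k,\Gamma)=\operatorname{Tor}_b^I(k,k).$$
For a left $\Gamma$-module $N$ there is a natural change-of-rings spectral sequence
$$E^2_{a,b}=\operatorname{Tor}_a^\Gamma(M_b,N)\ \Longrightarrow\ \operatorname{Tor}_{a+b}^H(k,N).$$
It filters $\operatorname{Tor}_s^H(k,N)$ with $s+1$ quotients. A composite of $s+1$ maps, each zero on all these quotients, is zero. So one of the maps in (6.2) induces a nonzero map on some $E^2_{a,b}$ with $a+b=s$, in internal degree $T+\delta$. Since $\Gamma$ is free over $Q$, this says that for some $e$ the map
$$\operatorname{Tor}_a^Q(M_b,Q\omega_e\cdots\omega_s)\longrightarrow\operatorname{Tor}_a^Q(M_b,Q\omega_{e+1}\cdots\omega_s) \tag{6.3}$$
is nonzero in degree $T+\delta$.

Write $Q=Q_e\otimes Q'$ and $N'=Q'\omega_{e+1}\cdots\omega_s$. The inclusion of modules in (6.3) is $k\omega_e\otimes N'\subset Q_e\otimes N'$. Choose minimal free resolutions $P$ of $k\omega_e$ over $Q_e$ and $P'$ of $N'$ over $Q'$. The inclusion lifts to the map of free $Q$-resolutions
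$$\phi\otimes1:P\otimes P'\longrightarrow Q_e\otimes P',$$
where $\phi$ is the composite $P\to k\omega_e\subset Q_e$. The image of this lift lies in $\omega_e(Q_e\otimes P')$. After tensoring with $M_b$ over $Q$, the image lies in a direct sum of copies of $M_b\omega_e$. These copies are shifted by the internal degrees of the generators of $P'$, which are nonnegative.

Since (6.3) is nonzero, there is a homogeneous $v\in M_b$ such that $v\omega_e$ is nonzero and has degree at most $T+\delta$. The annihilator of $v$ in $Q_e$ does not contain $\omega_e$, so it is zero. Hence $vQ_e$ is free over $Q_e$, and it lies in degrees at most $T+\delta$. By Lemma 2.1(b) and (2.3), applied to $B/\!/B_{2n}$ at $t=1$,
$$2^{\lfloor D_i/(s+1)\rfloor}\ \le\ \dim(M_b)_{\le T+\delta}\ \le\ \Big(1+2\gamma_{B/\!/B_{2n}}^{\le T+\delta}(1)\Big)^s. \tag{6.4}$$

*Step 3: estimate the right side.* Put $f_i=2+\max_{j\le i}D_j$. By the height bound,
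$$T\le q\sum_{j\le i}2^{j+1}D_j\le q\,2^{i+2}f_i.$$
So there is a constant $c>0$, independent of $i$, such that
$$T+\delta<2^{i'},\qquad\text{where }i'=i+\lceil c\log f_i\rceil.$$

By Borel's theorem, $B/\!/B_{2n}$ is a tensor product of monogenic algebras of dimension at most $q$. There is one for each basis element of $J/J^2$ of degree at least $2n$. The Hilbert series of such an algebra, on a generator of degree $d$, is a product of at most $q$ series $\varphi_{d'}$ with $d'\ge d$. Consequently
$$\gamma_{B/\!/B_{2n}}^{\le T+\delta}(1)\le q\,(i'-i)f_{i'}=O(f_{i'}^2).$$
By (6.4), $D_i=O(\log f_{i'})$. Both $f_i$ and $i'$ are nondecreasing in $i$. So there is a constant $c_1$ with
$$f_i\le c_1\log f_{i'}\qquad\text{for all }i. \tag{6.5}$$

*Step 4: conclusion.* The hypothesis gives $\log f_i=O(i^4)$, and so $i'=O(i^4)$. Then (6.5) gives $f_i=O(i^{16})$. It follows that $i'\le2i$ for large $i$, and (6.5) yields $f_{2i}\ge e^{f_i/c_1}$.

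If $(f_i)$ were unbounded, we would have $f_{2i}\ge f_i^2$ for all large $i$. For a fixed large $i$ this gives $f_{2^ai}\ge2^{2^a}$ for all $a\ge0$. That contradicts the polynomial bound on $f_i$. ∎

**End of the proof of Theorem C.** Let $B=H^*(\Omega X)$. Take $n=2^{i+1}$ and $t=1-1/n$. By (3.4), (3.1) and (5.3),
$$D_i\le4\gamma_B^{\le n}(t)\le8\kappa\,S(n+1;t)\le\exp(O(i^4)).$$
By Proposition 6.1, the $D_i$ are bounded. So $B$ has $O(\log n)$ algebra generators of degree at most $n$, and each has height at most $q$. Hence
$$\beta_{\Omega X}(n)\le q^{O(\log n)}=n^{O(1)}.\qquad∎$$

## 7. Applications

**Proof of Corollary D.** (1) We use the theorem of Gromov [Gr], as sharpened by Ballmann and Ziller [BZ]. For a bumpy metric on a closed simply connected manifold, there are $a,b>0$ such that, for large $T$, the number of geometrically distinct closed geodesics of length at most $T$ is at least $a\max_{i\le bT}b_i(LM)$. By Theorems B and C, this maximum grows exponentially.

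(2) Suppose that $H^*(M;\mathbb F_p)$ is generated by one element for every $p$. Then it is never nonzero in two consecutive degrees, so $H^*(M;\mathbb Z)$ is torsion-free. The powers of an integral generator in the lowest nonzero positive degree span modulo every prime. Hence they span integrally, contrary to the hypothesis.

So $H^*(M;\mathbb F_p)$ needs two generators for some $p$. If $H_*(\Omega M;\mathbb F_p)$ has polynomial growth, the mod $p$ Betti numbers of $LM$ are unbounded by Jones and McCleary [JM]. Otherwise they are unbounded by Theorems B and C. By the theorem of Gromoll and Meyer [GM], unbounded Betti numbers of $LM$ give infinitely many geometrically distinct closed geodesics for every metric. ∎

**Proof of Corollary E.** (1) Let $\psi:LX\to LX$ send a loop to its $p$-fold iterate. By the pullback square of [BHM], which is the starting point of [Hs], the fibre of
$$TC(X;p)\longrightarrow\Sigma\Sigma^\infty(LX_{hS^1})_+$$
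is $p$-adically equivalent to the fibre of $1-\psi$ on $\Sigma^\infty LX_+$.

We recall why this fibre is small (compare [B+]). The map $\psi$ lies over $X$ and restricts to the $p$th power map of $\Omega X$. The latter induces zero on the indecomposables of $H^*(\Omega X;\mathbb F_p)$, so it is nilpotent in each positive degree. By the relative Serre spectral sequence, $\psi$ is nilpotent on each $H^n(LX,X;\mathbb F_p)$. Thus $1-\psi$ is invertible on $H^n(LX;\mathbb F_p)$ for $n>\dim X$. It follows that
$$H_n(TC(X;p);\mathbb F_p)\cong H_{n-1}(LX_{hS^1};\mathbb F_p)\qquad(n>\dim X+1).$$
Over any field, the fibrations $S^1\to LX\to LX_{hS^1}$ and $LX\to LX_{hS^1}\to BS^1$ give
$$\tfrac12\beta_{LX}(n)\le\beta_{LX_{hS^1}}(n)\le(n+1)\beta_{LX}(n). \tag{7.1}$$
Now apply Theorems A, B and C.

(2) The stable parametrized $h$-cobordism theorem [WJR] gives $\mathcal H(X)\simeq\Omega^{\infty+1}Wh(X)$. Here $Wh(X)$ is the cofibre of the map from $\Sigma^\infty X_+$ to Waldhausen's spectrum $A(X)$. A tilde will denote the reduced summand, complementary to the value at a point. The spectrum $\widetilde{Wh}(X)$ is connective and has finitely generated homotopy groups [Dw].

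Over $\mathbb Q$, we have $\pi_n\widetilde A(X)\otimes\mathbb Q\cong H_{n-1}(LX_{hS^1},BS^1;\mathbb Q)$ by [Go]. The claim follows from (7.1) and Theorems B and C.

Over $\mathbb F_p$, the cyclotomic trace $\widetilde A(X)\to\widetilde{TC}(X;p)$ is a $p$-adic equivalence for simply connected $X$ [B+]. The Betti numbers of $TC(*;p)$ and of $X$ are bounded. So by part (1), the mod $p$ homology of $\widetilde{Wh}(X)$ grows exponentially. The Postnikov tower of this spectrum gives
$$\beta_{\widetilde{Wh}(X)}(n)\le\Big(\sum_{i\le n}a_i\Big)\sum_{j\le n}\dim\pi_j\widetilde{Wh}(X)\otimes\mathbb F_p.$$
The first factor is subexponential, so the second grows at least exponentially. ∎
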